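# Monotone adversarial bandits and truthful ad auctions with √T regret

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bandit algorithm is monotone if improving an arm's outcomes never makes that arm less likely to be played. This property is what turns a bandit algorithm into a truthful pay-per-click auction. Against an oblivious adversary, the best known regret for a monotone algorithm has been Õ(k^{1/3}T^{2/3}) since 2009. We give an exactly monotone algorithm with regret O(√(kT log k)). This matches Exp3 and is optimal in T. It yields exactly truthful auctions with the same regret on arbitrary click sequences.

## 1. The problem and the results

There are $k\ge2$ arms and $T$ rounds. A loss table $\ell\in[0,1]^{T\times k}$ is fixed in advance. In round $\tau$ the algorithm plays an arm $I_\tau$ and sees only $\ell_{\tau,I_\tau}$. Its regret is

$$\mathbb E\sum_\tau \ell_{\tau,I_\tau}-\min_i\sum_\tau\ell_{\tau,i}.$$

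The algorithm is **monotone** if, for every table, arm $i$ and round $\tau$, lowering entries of column $i$ never lowers $\Pr[I_\tau=i]$.

The motivation is the pay-per-click auction of Babaioff, Sharma and Slivkins [BSS] and Devanur and Kakade [DK]. Advertiser $i$ has a private value $v_i\in[0,1]$ per click and submits one bid $b_i\in[0,1]$. An unknown table $c\in\{0,1\}^{T\times k}$ says which ads would be clicked in which rounds. The seller shows one ad per round and observes only whether that ad is clicked.

A mechanism is **ex-post truthful** if, for every click table and all bids of the others, bidding $v_i$ maximizes $i$'s expected utility. The expectation is only over the mechanism's own coins. ([BSS] call this weakly truthful.) The allocation rule must then be **ex-post monotone**: on every table, $i$'s expected number of clicks is nondecreasing in $b_i$.

### Previous results

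- Without monotonicity, Exp3 has regret $O(\sqrt{kT\log k})$. The minimax regret for $T\ge k$ is $\Theta(\sqrt{kT})$ [ACFS, AB].
- For adversarial clicks, [BSS] gave an ex-post truthful mechanism with regret $O((k\log k)^{1/3}T^{2/3})$. It builds on an algorithm of Awerbuch and Kleinberg [AK] and learns only from rounds whose allocation ignores the bids.
- Babaioff, Kleinberg and Slivkins [BKS] showed how to turn any ex-post monotone rule into an ex-post truthful mechanism. They obtained regret $\tilde O(\sqrt{kT})$, but only for i.i.d. clicks.

Whether $\sqrt T$ regret is possible for adversarial clicks was left open in this line of work; see [BSS] and Slivkins's COLT 2011 open-problem note [S]. I know of no improvement on the exponent $2/3$ for general $k$. Collina, Gupta and Roth [CGR] later used the entrywise notion of monotonicity defined above for repeated contracting.

### New results

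**Theorem 1.** For all $k\ge2$ and $T\ge1$ there is a monotone bandit algorithm with regret $O(\sqrt{kT\log k})$ on every loss table.

Write $C_i=\sum_\tau c_{\tau,i}$.

**Theorem 2.**

(a) There is an ex-post truthful, individually rational mechanism whose expected welfare, for all values and every click table, is at least
$$\max_i v_iC_i-O(\sqrt{kT\log k}).$$

(b) Suppose the values are independent, with known positive densities on $[0,1]$ and nondecreasing Myerson virtual values $\varphi_i$. Suppose also that the slot may be left empty. Then there is an ex-post truthful, individually rational mechanism whose expected revenue on every click table is at least
$$\mathbb E\max_i\varphi_i(v_i)^+C_i-O(\sqrt{kT\log k}).$$

The benchmark in (b) is the optimal revenue of a seller who knows the click table and sells all $T$ rounds as one lot [M].

With the lower bound of [ACFS], these theorems show that the optimal monotone regret and the optimal truthful welfare regret are $\Theta(\sqrt T)$ for every fixed $k$. A factor $\sqrt{\log k}$ remains between the upper and lower bounds. The implied constants are absolute, and I have not optimized them.

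### The idea

Our proof loosely resembles the coupling argument of Kakade, Lobel and Nazerzadeh [KLN]. In their mechanism, an agent's initial report affects the allocation only by reweighting its rewards in a bandit problem. They draw every arm's experience in advance, run two reports on that same sample, and show that the higher report stays ahead. This works because an arm's state is frozen while it is not played, so both runs see the same experience.

Against an adversary, a different report changes which entries of the table are seen. We obtain a common sample by drawing in advance a family of observation schedules with geometrically decreasing rates. The algorithm's state determines only how these schedules are blended, and it does so smoothly. Two nearby reports therefore give nearby runs on the same sample.

The higher report need not stay ahead on every sample. Moreover, the samples on which the allocation is most sensitive may be rare. Section 4 supplies the tools to show that the higher report stays ahead on average, even when samples are weighted by this sensitivity.

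Several ingredients are standard: designated sampling rounds [AK, BKS], a mixed Tsallis–Shannon regularizer [ZS], smooth-norm martingale estimates [P], and the Gibbs variational inequality. The facts we need about them are proved below.

## 2. The algorithm

Throughout, $\|\cdot\|$ is the sup norm, $e_i$ is the $i$-th unit vector, and $\odot$ is the coordinatewise product. Put

$$r=2\lceil 6\ln k+28\rceil,\qquad n=\lceil T/k\rceil .$$

If $n<r$, play uniformly at random. This is monotone and has regret at most $T\le\sqrt{kTr}$.

Assume from now on that $n\ge r$. Pad the table with zero rows so that it consists of $n$ blocks of $k$ rounds. Note that $kn\le 2T$. Set

$$\eta=\frac{2^{-19}}{\sqrt{nr}},\qquad \beta=\sqrt{r/n},\qquad M=1+\lfloor\log_{16}(n/r)\rfloor,$$

$$p_m=\frac{16^{-m}}{64}\quad(0\le m\le M),\qquad \gamma=p_M .$$

Thus $n/r<16^M\le16n/r$. We call $m$ a *level*.

### Arm weights

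The function

$$g(x)=\frac{4}{3\eta}x^{-3/4}-\frac{\ln x}{\beta}$$

is a decreasing bijection from $(0,\infty)$ to $\mathbb R$. For $S\in\mathbb R^k$, define $x(S)\in(0,k)^k$ by

$$g(x_j(S))=S_j+\lambda,\qquad\sum_jx_j(S)=k .$$

There is a unique such $\lambda$, and $x(S)$ is smooth by the implicit function theorem. Let

$$a(x)=-\frac1{g'(x)}=\Big(\frac{x^{-7/4}}\eta+\frac{1}{\beta x}\Big)^{-1}\le\min\{\eta x^{7/4},\ \beta x\}. \tag{1}$$

Write $a_j=a(x_j(S))$. Differentiating in a direction $h$ gives

$$\nabla x_j(S)\cdot h=-a_j(h_j-\bar h),\qquad \bar h=\frac{\sum_l a_lh_l}{\sum_l a_l}. \tag{2}$$

### Blending the levels

Let $\theta(x)=\min\{M,\max\{0,\log_{16}(1/x)\}\}$. Define

$$\chi_m(x)=\cos^2\!\big(\tfrac\pi2(\theta(x)-m)\big)\quad\text{if }|\theta(x)-m|<1,$$

and $\chi_m(x)=0$ otherwise. These functions sum to $1$, and at most two are nonzero at any $x$. They are $C^1$, because their derivatives in $\theta$ vanish at integers. The definition gives three facts.

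- **(F1)** We have $|x\chi_m'(x)|\le\pi/(2\ln16)<1$, and $\chi_m'(x)\ne0$ implies $x<16^{1-m}$.
- **(F2)** If $\chi_m(x)>0$ and $m<M$, then $x>16^{-m-1}=4p_m$.
- **(F3)** If $\chi_m(x)>0$, then $m=0$ or $x<16^{1-m}$. In either case $1/p_m\le64+1024/x$.

### The procedure

Start with $S_1=0$. In block $t=1,\dots,n$, let $x_t=x(S_t)$ and define the distribution

$$q_{t,j}=\frac{(1-\gamma)x_{t,j}+\gamma}{k}.$$

1. Draw a uniformly random bijection between the arms and the rounds of the block. Each arm *owns* its round. Let $y_{t,j}$ be the loss of arm $j$ in the round it owns.
2. Draw independent coins $B_{t,m}\sim\mathrm{Bernoulli}(p_m)$ for $0\le m\le M$. Set
$$W_{t,j}=\sum_m\chi_m(x_{t,j})\,B_{t,m}/p_m .$$
3. In the round owned by $j$, if $W_{t,j}>0$, play $j$ and observe $y_{t,j}$. Otherwise play a fresh sample from the distribution $\nu_t$ below and ignore the feedback.
4. Set $S_{t+1,j}=S_{t,j}+W_{t,j}\,y_{t,j}$. This uses only observed losses.

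To define $\nu_t$, let

$$\sigma_{t,j}=\Pr[W_{t,j}>0\mid S_t]=1-\prod_{m:\,\chi_m(x_{t,j})>0}(1-p_m).$$

By (F2), $\sigma_{t,j}\le x_{t,j}/2+\gamma<kq_{t,j}$. Hence

$$\nu_{t,j}=\frac{q_{t,j}-\sigma_{t,j}/k}{1-\sum_l\sigma_{t,l}/k}$$

is a probability distribution. The owner of a fixed round $\tau$ in block $t$ is uniform and independent of the coins. Therefore

$$\Pr[I_\tau=j\mid S_t]=\frac{\sigma_{t,j}}k+\Big(1-\sum_l\frac{\sigma_{t,l}}k\Big)\nu_{t,j}=q_{t,j}. \tag{3}$$

The bijections and coins do not depend on the losses, so we may regard them as drawn in advance.

## 3. Regret

Let $\psi(u)=(u\ln u-u)/\beta-\frac{16}{3\eta}u^{1/4}$, with $\psi(0)=0$. Then $\psi'=-g$, so $\psi$ is strictly convex. Define

$$\Phi(S)=\frac1k\min\Big\{\sum_j\big(u_jS_j+\psi(u_j)\big):\ u\ge0,\ \sum_ju_j=k\Big\}.$$

The unique minimizer is $x(S)$, so $\nabla\Phi(S)=x(S)/k$. We have $\Phi(0)=\psi(1)$. Testing $u=ke_i$ gives, for every arm $i$,

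$$\Phi(S)-\Phi(0)\le S_i+\frac{\ln k}\beta+\frac{16}{3\eta}. \tag{4}$$

Let $z\ge0$. By (1) and (2), $\frac{d}{ds}x_j(S+sz)\ge-\beta z_j\,x_j(S+sz)$. Thus $x_j(S+sz)\ge x_j(S)(1-\beta sz_j)$ for $s\ge0$. Integrating $\nabla\Phi$ along the segment gives

$$\frac1k\langle x(S),z\rangle\le\Phi(S+z)-\Phi(S)+\frac\beta{2k}\sum_jx_j(S)z_j^2. \tag{5}$$

Apply (5) with $S=S_t$ and $z_j=W_{t,j}y_{t,j}$. Given the past, $z_j$ has mean $\bar\ell_{t,j}$, the average loss of arm $j$ in block $t$. By convexity of the square and (F3),

$$\mathbb E[z_j^2\mid S_t]\le\sum_m\frac{\chi_m(x_{t,j})}{p_m}\le64+\frac{1024}{x_{t,j}}.$$

So the last term of (5) has expectation at most $544\beta$.

By (3), the expected loss in block $t$ is at most $\mathbb E\langle x_t,\bar\ell_t\rangle+k\gamma$. Sum (5) over $t$, and use (4) together with $k\,\mathbb ES_{n+1,i}=\sum_\tau\ell_{\tau,i}$. The regret is at most

$$k\Big(\frac{\ln k}\beta+\frac{16}{3\eta}+544\beta n+\gamma n\Big).$$

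Since $\gamma n\le r\le\sqrt{nr}$, this is $O(k\sqrt{nr})=O(\sqrt{kT\log k})$.

## 4. Two lemmas on nested averages

In this section the only randomness is the coins, so the probability space is finite. Write

$$\varepsilon_{t,m}=B_{t,m}/p_m-1 .$$

This variable has mean zero, lies in $[-1,1/p_m]$, and has second moment at most $1/p_m$.

Let $\mathbb E_m$ average over all coins of level $m$, with the other coins held fixed. Put $r_m=2^mr$ and define

$$\mathcal L_mf=\frac1{r_m}\ln\mathbb E_m e^{r_mf},\qquad \mathcal Lf=\mathcal L_M\cdots\mathcal L_1\mathcal L_0f .$$

Thus $\mathcal Lf$ is a number. Each $\mathcal L_m$ preserves order and commutes with adding constants. By Jensen's inequality, $\mathbb E_mf\le\mathcal L_mf$.

The first lemma bounds $\mathcal L$ for processes with small noise.

**Lemma 3.** Let $\kappa=256\eta=2^{-11}/\sqrt{nr}$. Suppose $V_1=0\in\mathbb R^k$ and

$$V_{t+1}=V_t+\sum_{m=0}^M\varepsilon_{t,m}D_{t,m},$$

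where $D_{t,m}$ depends only on coins of blocks before $t$ and

$$\|D_{t,m}\|\le\kappa\,8^{-m}\max\{1,\|V_t\|\}.$$

Then $\mathcal L\big[\ln\max\{1,\|V_t\|\}\big]\le1$ for every $t\le n+1$.

**Proof.** Recall that $r$ is even. Let $N(v)=(1+\sum_jv_j^r)^{1/r}$ and $G=\ln N$. Then $N(v)\ge\max\{1,\|v\|\}$ and $G(0)=0$. So it suffices to prove

$$\mathcal L\,G(V_{t+1})\le\mathcal L\,G(V_t)+1/n. \tag{6}$$

*Step 1: derivative bounds.* Differentiation and Hölder's inequality give

$$\Big|\frac d{ds}G(v+sD)\Big|\le\frac{\|D\|_r}{N(v+sD)},\qquad \frac{d^2}{ds^2}G(v+sD)\le\frac{r\|D\|_r^2}{N(v+sD)^2}. \tag{7}$$

Put $\mu_m=4\kappa8^{-m}$. Since $4^M\le4\sqrt{n/r}$,

$$r_m\mu_m/p_m=256\,r\kappa\,4^m\le\tfrac12\qquad(0\le m\le M). \tag{8}$$

Since $k^{1/r}\le2$, we have $\|D_{t,m}\|_r\le\frac12\mu_mN(V_t)$. It follows, using (8) with $m=M$, that

$$\sum_m\|D_{t,m}\|_r/p_m\le256\,\kappa\,2^MN(V_t)\le\tfrac12N(V_t).$$

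We add the levels one at a time. Let $U_m=V_t+\sum_{l<m}\varepsilon_{t,l}D_{t,l}$, so that $U_0=V_t$ and $U_{M+1}=V_{t+1}$. For $|s|\le1/p_m$, the triangle inequality gives $N(U_m+sD_{t,m})\ge N(V_t)/2$. By (7), the function $f(s)=G(U_m+sD_{t,m})$ satisfies

$$|f'|\le\mu_m,\qquad f''\le r\mu_m^2$$

on this interval, for every outcome of the coins.

*Step 2: the levels below $m$.* For any smooth family $f(s)$ of random variables,

$$(\mathcal L_lf)'=\widetilde{\mathbb E}f',\qquad(\mathcal L_lf)''=\widetilde{\mathbb E}f''+r_l\widetilde{\mathrm{Var}}(f'),$$

where the tilde denotes the law of the level-$l$ coins reweighted in proportion to $e^{r_lf}$. So $h(s)=\mathcal L_{m-1}\cdots\mathcal L_0f(s)$ satisfies

$$|h'|\le\mu_m,\qquad h''\le\Big(r+\sum_{l<m}r_l\Big)\mu_m^2=r_m\mu_m^2 .$$

The function $h$ does not depend on the coin $B_{t,m}$. Writing $\varepsilon=\varepsilon_{t,m}$, we have

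$$\mathcal L_{m-1}\cdots\mathcal L_0\,G(U_m)=h(0),\qquad \mathcal L_{m-1}\cdots\mathcal L_0\,G(U_{m+1})=h(\varepsilon).$$

*Step 3: one coin.* By Taylor's theorem,

$$r_m\big(h(\varepsilon)-h(0)\big)\le Y:=r_mh'(0)\varepsilon+\tfrac12r_m^2\mu_m^2\varepsilon^2 .$$

By (8), $|Y|\le\frac54r_m\mu_m|\varepsilon|<1$, so $e^Y\le1+Y+Y^2$. Averaging over $B_{t,m}$ alone gives

$$\mathbb E_{B_{t,m}}e^Y\le1+3r_m^2\mu_m^2/p_m .$$

Now average over the other coins of level $m$ and take logarithms. For every outcome of the higher levels,

$$\mathcal L_mh(\varepsilon)\le\mathcal L_mh(0)+3r_m\mu_m^2/p_m .$$

Applying the remaining operators, and noting that $3r_m\mu_m^2/p_m=3072\,r\kappa^22^{-m}$, we get

$$\mathcal L\,G(U_{m+1})\le\mathcal L\,G(U_m)+3072\,r\kappa^22^{-m}.$$

Summing over $m$ proves (6), because $6144\,r\kappa^2<1/n$. ∎

The second lemma turns a bound on $\mathcal L$ into a bound on a weighted expectation. The weight may vary greatly overall, provided the low levels have only a limited effect on it.

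**Lemma 4.** Let $w>0$ and $F\ge0$ be random variables with $\mathcal LF\le1$. Suppose that for each $m=0,\dots,M$ there are

- a random variable $w_m>0$ depending only on coins of levels greater than $m$, and
- a random variable $F_m\ge0$ with $\mathcal LF_m\le1$,

such that

$$|\ln w-\ln w_m|\le\alpha_m+3F_m,\qquad\text{where }\alpha_m=3\ln k+7m. \tag{9}$$

Then $\mathbb E[we^F]\le e^2\,\mathbb E[w]$.

**Proof.** Let $u_0=we^F$ and $u_{m+1}=\mathbb E_mu_m$. Let $Q$ be the probability measure with density $u_0/\mathbb Eu_0$. Under $Q$, the conditional law of level $m$ given the higher levels has density $\rho_m=u_m/u_{m+1}$. Put

$$H_m=\mathbb E_Q\ln\rho_m,\qquad K=\sum_mH_m/r_m .$$

Each $H_m$ is an average of relative entropies, so $H_m\ge0$.

We first show that every random variable $f$ satisfies

$$\mathbb E_Qf\le\mathcal Lf+K. \tag{10}$$

Let $f_0=f$ and $f_{m+1}=\mathcal L_mf_m$. Jensen's inequality gives

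$$\mathbb E_m\big[\rho_m(r_mf_m-\ln\rho_m)\big]\le\ln\mathbb E_me^{r_mf_m}=r_mf_{m+1}.$$

Hence $\mathbb E_Qf_m\le\mathbb E_Qf_{m+1}+H_m/r_m$. Summing over $m$ proves (10).

Next we bound $K$. Let $\bar F_m=\mathbb E_m\cdots\mathbb E_0F_m$. This variable is unchanged by $\mathcal L_0,\dots,\mathcal L_m$, and it is at most $\mathcal L_m\cdots\mathcal L_0F_m$. So $\mathcal L\bar F_m\le\mathcal LF_m\le1$. By (9), Jensen's inequality and $F\ge0$,

$$\ln u_0\le\ln w_m+\alpha_m+3F_m+F,\qquad \ln u_{m+1}\ge\ln w_m-\alpha_m-3\bar F_m .$$

Apply (10) to each of $F$, $F_m$ and $\bar F_m$. This gives

$$H_m\le\sum_{l\le m}H_l=\mathbb E_Q\ln\frac{u_0}{u_{m+1}}\le2\alpha_m+7(1+K).$$

Therefore

$$rK\le\sum_{m\ge0}2^{-m}(6\ln k+14m+7+7K)=12\ln k+42+14K .$$

Since $r\ge12\ln k+56$, we conclude that $K\le1$. Then (10) gives $\mathbb E_QF\le2$, and

$$\frac{\mathbb E[w]}{\mathbb E[we^F]}=\mathbb E_Qe^{-F}\ge e^{-\mathbb E_QF}\ge e^{-2}. \qquad∎$$

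## 5. Monotonicity

Fix an arm $i$. Define the vector $X_m(S)=\big(\chi_m(x_j(S))\big)_{j\le k}$ and the *sensitivity*

$$w(S)=-\frac{\partial x_i}{\partial S_i}(S)=\Big(\frac1{a_i}+\frac1{\sum_{j\ne i}a_j}\Big)^{-1}.$$

**Lemma 5.** For all $S,S',h\in\mathbb R^k$:

(a) $\|X_m(S)-X_m(S')\|\le16\eta\,8^{-m}\|S-S'\|$.

(b) $|\ln w(S)-\ln w(S')|\le3\ln\big(1+2k\eta\|S-S'\|\big)$.

(c) $-\nabla x_i(S)\cdot h\ge w(S)\big(1-2\|h-e_i\|\big)$.

**Proof.** By (1) and (2),

$$|\nabla x_j\cdot h|\le2\eta x_j^{7/4}\|h\|. \tag{11}$$

(a) By (F1) and (11), the derivative of $\chi_m(x_j(S))$ in direction $h$ has absolute value at most $2\eta(16^{1-m})^{3/4}\|h\|=16\eta8^{-m}\|h\|$.

(b) By (11), the map $S\mapsto x_j(S)^{-3/4}$ is $2\eta$-Lipschitz. Put $R=1+2k\eta\|S-S'\|$. Since $x_j\le k$, the numbers $x_j(S)$ and $x_j(S')$ are within a factor $R^{4/3}$ of each other. By the formula in (1), each $a_j$ changes by a factor of at most $R^{7/3}$. The same holds for $w$, which is increasing and homogeneous of degree one in $(a_1,\dots,a_k)$.

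(c) By (2), $-\nabla x_i\cdot h$ equals $w(S)$ times a convex combination of the differences $h_i-h_j$ with $j\ne i$. Each difference is at least $1-2\|h-e_i\|$. ∎

Once the bijections are fixed, the vectors $y_t$ are deterministic. Since $\sum_m\chi_m=1$, the update in step 4 reads

$$S_{t+1}=S_t+y_t+\sum_m\varepsilon_{t,m}\;y_t\odot X_m(S_t). \tag{12}$$

**Proposition 6.** Fix $0\le L\le n$ and $y_1,\dots,y_L\in[0,1]^k$. Run (12) from any deterministic $S_1\in\mathbb R^k$. Then $\mathbb E\,x_i(S_{L+1})$ is decreasing in the $i$-th coordinate of $S_1$.

**Proof.** We use two couplings, both on the same coins.

*Changing the starting point.* Let $J_t=\partial S_t/\partial S_{1,i}$. It exists because (12) is $C^1$. We have $J_1=e_i$ and

$$J_{t+1}=J_t+\sum_m\varepsilon_{t,m}\;y_t\odot\big(X_m'(S_t)J_t\big),$$

where $X_m'$ is the Jacobian. Put $V_t=15(J_t-e_i)$. By Lemma 5(a), the coefficient of $\varepsilon_{t,m}$ in $V_{t+1}-V_t$ has norm at most

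$$16\eta8^{-m}(15+\|V_t\|)\le\kappa8^{-m}\max\{1,\|V_t\|\}.$$

So Lemma 3 shows that $F=\ln\max\{1,\|V_{L+1}\|\}$ satisfies $\mathcal LF\le1$.

*Removing the noise of the low levels.* For each $m$, let $S^{(m)}_t$ follow (12) from the same $S_1$, with $\varepsilon_{t,l}$ replaced by $0$ for all $l\le m$. This process depends only on levels greater than $m$. Put

$$V^{(m)}_t=16\eta8^{-m}\big(S_t-S_t^{(m)}\big).$$

Consider the coefficient of $\varepsilon_{t,l}$ in $V^{(m)}_{t+1}-V^{(m)}_t$.

- For $l\le m$, it is $16\eta8^{-m}\,y_t\odot X_l(S_t)$. Its norm is at most $16\eta8^{-l}$.
- For $l>m$, it is $16\eta8^{-m}\,y_t\odot\big(X_l(S_t)-X_l(S^{(m)}_t)\big)$. By Lemma 5(a), its norm is at most $16\eta8^{-l}\|V^{(m)}_t\|$.

So Lemma 3 shows that $F_m=\ln\max\{1,\|V^{(m)}_{L+1}\|\}$ satisfies $\mathcal LF_m\le1$.

*Conclusion.* Let $w=w(S_{L+1})$ and $w_m=w(S^{(m)}_{L+1})$. By Lemma 5(b),

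$$|\ln w-\ln w_m|\le3\ln\big(1+k8^{m-1}\|V^{(m)}_{L+1}\|\big)\le3\ln(k8^m)+3F_m\le\alpha_m+3F_m .$$

Lemma 4 therefore applies, and it gives

$$\mathbb E\big[w\,\|J_{L+1}-e_i\|\big]\le\tfrac1{15}\mathbb E[we^F]\le\tfrac{e^2}{15}\,\mathbb E[w].$$

The expectation is a finite sum whose probabilities do not depend on $S_1$, so we may differentiate inside it. By Lemma 5(c),

$$-\frac{\partial}{\partial S_{1,i}}\mathbb E\,x_i(S_{L+1})=\mathbb E\big[-\nabla x_i(S_{L+1})\cdot J_{L+1}\big]\ge\Big(1-\frac{2e^2}{15}\Big)\mathbb E[w]>0. \qquad∎$$

**Proof of Theorem 1.** The regret was bounded in Section 3. By (3), it remains to show that lowering a single entry $\ell_{\tau,i}$ does not lower $\mathbb E\,x_i(S_t)$ for any $t$.

Let round $\tau$ lie in block $s$. Condition on all the bijections and on the coins of blocks $1,\dots,s$. If $i$ does not own round $\tau$, no state changes.

If $i$ owns round $\tau$, then $S_1,\dots,S_s$ and $W_{s,i}\ge0$ do not change. Lowering the entry by $\Delta$ replaces $S_{s+1}$ by $S_{s+1}-\Delta W_{s,i}e_i$. The later vectors $y_t$ are unchanged, and the later coins are independent of the conditioning. Proposition 6, started at block $s+1$, shows that the conditional expectation of $x_i(S_t)$ does not decrease for any $t>s$. Averaging completes the proof. ∎

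Theorem 1 does not require knowing $T$. Independent restarts on epochs of doubling length preserve both monotonicity and the order of the regret.

## 6. Truthful mechanisms

We use the following published result.

**Theorem (Babaioff, Kleinberg and Slivkins [BKS]).** Let $\mathcal A$ be an ex-post monotone allocation rule for values in $[0,1]$, and let $\delta\in(0,1)$. There is a mechanism with these properties.

- Independently for each agent, it keeps the bid with probability $1-\delta$ and otherwise multiplies it by a random factor in $[0,1]$.
- It runs $\mathcal A$ once on the resulting bids. Payments depend only on the bids, the random factors and the realized allocation (here, the observed clicks).
- It is ex-post truthful, it is individually rational in every realization, and a zero bid pays zero.

**Proof of Theorem 2.** Let $R_T=O(\sqrt{kT\log k})$ be the bound of Theorem 1, and take $\delta=1/\sqrt{kT}$. With probability at least $1-k\delta$, no bid is modified. Note that $k\delta T=\sqrt{kT}$.

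(a) Run our algorithm on the losses $\ell_{\tau,i}=1-b_ic_{\tau,i}$. Raising $b_i$ lowers only entries of column $i$. By Theorem 1, the expected number of clicks $\sum_\tau c_{\tau,i}\Pr[I_\tau=i]$ does not decrease. So the rule is ex-post monotone, and the cited theorem makes it truthful.

On unmodified truthful bids, the expected welfare is at least $\max_iv_iC_i-R_T$. Welfare always lies in $[0,T]$, so modifying the bids costs at most a further $k\delta T$.

(b) As in [KLN], weight the rewards by virtual values. Since $\varphi_i\le1$, we may use the losses $\ell_{\tau,i}=1-\varphi_i(b_i)^+c_{\tau,i}$. When the algorithm selects an advertiser with $\varphi_i(b_i)\le0$, leave the slot empty. That advertiser's loss is known to be $1$, so no feedback is lost. This rule is ex-post monotone, and we again apply the cited theorem.

By Myerson's identity [M], the expected revenue equals the expectation of the virtual surplus

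$$\sum_i\varphi_i(v_i)\cdot(\text{clicks received by }i).$$

Modified bids never exceed the original ones, so only advertisers with $\varphi_i(v_i)>0$ receive clicks. The virtual surplus therefore always lies in $[0,T]$. Given the values, and given that no bid is modified, its expectation is at least $\max_i\varphi_i(v_i)^+C_i-R_T$. Modifying the bids again costs at most $k\delta T$. ∎

**Limitations.** The results concern oblivious adversaries, as in the original question. The payments inherit the occasional large rebates of the [BKS] transformation. Whether a monotone algorithm can also remove the factor $\sqrt{\log k}$ remains open.
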